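\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\hA}{\widehat{A}}
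\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}

\title{Global generation after isogeny in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove positive characteristic versions of the theorems of Chen--Jiang and Lombardi--Popa--Schnell. A Cartier module with surjective structural morphism on an abelian variety becomes globally generated after an isogeny. If it is simple, it becomes the pullback of an ample sheaf from a quotient. High pluricanonical pushforwards of $F$--pure pairs with relatively ample log canonical divisor also become globally generated. We deduce a version of Kawamata's structure theorem for varieties of maximal Albanese dimension. No ordinarity or separability is assumed.
\end{abstract}

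\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background from characteristic zero}

Let $a \colon X \to A$ be a morphism from a smooth complex projective variety to an abelian variety. By generic vanishing, the sheaves $a_*\omega_X^{\otimes m}$ are nef. Nefness alone produces no sections, and the strongest form of the theory is the following statement, which does.

\begin{thm*}[\cite{CJ18, PPS17, LPS20}]
For every $m \geq 1$, the sheaf $a_*\omega_X^{\otimes m}$ becomes globally generated after pullback by an isogeny. Moreover, it becomes a direct sum of pullbacks of ample sheaves from quotients of $A$.
\end{thm*}

The proofs rely on Hodge theory in two ways. The cohomological support loci are torsion translates of abelian subvarieties, and the sheaves involved have semisimplicity properties which exclude unipotent vector bundles.

The geometric counterpart of this theorem is due to Kawamata \cite[Theorem 13]{Kaw81}. A normal variety which is finite over an abelian variety has an \'etale cover which is the product of an abelian variety and a variety of general type.

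\subsection{The situation in positive characteristic}

In characteristic $p > 0$, generic vanishing fails \cite{Fil18}, and $a_*\omega_X$ need not be nef. Hacon and Patakfalvi \cite{HP16} showed that generic vanishing holds up to nilpotence for all \emph{Cartier modules}, that is, for coherent sheaves $\cM$ with a morphism $F^s_*\cM \to \cM$. Baudin \cite{Bau25a} turned this into an equivalence of categories, and deduced that $H^0(X, \omega_X) \neq 0$ for every normal proper variety of maximal Albanese dimension.

Neither Hodge theoretic ingredient is available here. Cartier modules are not semisimple, and the linearity statement of \cite[Theorem A]{Bau25a}, which rests on \cite{PR04}, excludes supersingular factors. Pluricanonical sheaves raise a further problem: in order to give $\omega_X^{\otimes m}$ a Cartier structure, one must already have a pluricanonical section.

\subsection{Goal of the paper and new results}

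We show that global generation survives nevertheless, provided that inseparable isogenies are allowed. A Cartier module is \emph{$F$--pure} if its structural morphism is surjective. Every Cartier module agrees with an $F$--pure one up to nilpotence. We write $[n]$ for multiplication by $n$ on $A$.

\begin{thmletter}\label{A}
Let $\cM$ be an $F$--pure Cartier module on an abelian variety $A$. Then $[n]^*\cM$ is globally generated for every sufficiently divisible $n$.
\end{thmletter}

The decomposition into pullbacks of ample sheaves holds at the level of composition factors. Call a Cartier module \emph{simple} if it is non--zero, $F$--pure, and has no non--zero proper Cartier submodule.

\begin{thmletter}\label{B}
Let $\cM$ be a simple Cartier module on an abelian variety $A$. Then there exist an integer $n > 0$, a quotient $\pi \colon A \to A/B$ by an abelian subvariety, and an ample and globally generated sheaf $\cG$ on $A/B$, such that $[n]^*\cM \cong \pi^*\cG$.
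\end{thmletter}

Next come the pluricanonical sheaves. No global positivity or effectivity is assumed.

\begin{thmletter}\label{C}
Let $(X, \Delta)$ be a normal projective $F$--pure pair such that $r(K_X + \Delta)$ is Cartier for some $r$ prime to $p$. Let $a \colon X \to A$ be a morphism to an abelian variety such that $K_X + \Delta$ is $a$--ample. Then there exists $n > 0$ such that
\[ [n]^*a_*\cO_X(m(K_X + \Delta)) \]
is globally generated for all sufficiently large multiples $m$ of $r$. In particular, $K_X + \Delta$ is semiample.
\end{thmletter}

Finally, we obtain Kawamata's structure theorem. For a normal variety $X$, we denote by $\kappa(X)$ the Iitaka dimension of the Weil divisor $K_X$.

\begin{thmletter}\label{D}
Let $a \colon X \to A$ be a morphism from a normal projective variety to an abelian variety. Assume one of the following.
\begin{enumerate}
\item[(i)] The morphism $a$ is generically finite onto its image. In this case, let $X \to X_1 \to A$ be its Stein factorization.
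\item[(ii)] The variety $X$ is smooth and $K_X$ is $a$--ample. In this case, let $X_1 = X$.
\end{enumerate}
Then an abelian subvariety $B \subseteq A$ of dimension $\dim X - \kappa(X)$ acts on $X_1$ with finite stabilizers, and its general orbits are the fibers of the Iitaka fibration. There are an isogeny $A' \to A$ and a projective scheme $Z$ such that
\[ X_1 \times_A A' \cong B \times Z. \]
In case \textup{(ii)}, the underlying set of every fiber of the fibration defined by $K_X$ is an orbit. Moreover, for $m \gg 0$ and $n$ sufficiently divisible, $[n]^*a_*\omega_X^{\otimes m}$ is the pullback of an ample and globally generated sheaf on $A/B$.
\end{thmletter}

The examples of Section \ref{examples} explain the differences with characteristic zero. \'Etale isogenies do not suffice in Theorems \ref{A} and \ref{D}, there is no direct sum decomposition for general $F$--pure modules, and Theorem \ref{C} fails for $m = 1$.

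We do not treat pluricanonical pushforwards for arbitrary fibers. In particular, we do not answer the question raised in \cite{HPZ19} of whether $\kappa(X) = 0$ and $b_1(X) = 2\dim X$ characterize abelian varieties birationally.

\subsection{Ideas of the proof and earlier work}

For a non--zero map $\varphi \colon \cM \to k(x)$, consider the set $Z(\varphi) \subseteq \Pic^0(A)$ of those $\alpha$ such that some iterated self--extension of $\cP_\alpha$ maps to $\cM$ without being killed by $\varphi$. This set is closed, and generic vanishing up to nilpotence makes it non--empty. It suffices to find a torsion point in it.

Frobenius pushforward divides $\alpha$ by $p$, while multiplication of sections adds the $\alpha$'s. For the sheaves in Theorems \ref{A} and \ref{C}, the first effect dominates, so $Z(\varphi)$ contains points of arbitrarily small canonical height. The geometric Bogomolov conjecture, proved by Xie and Yuan \cite{XY22}, then provides the torsion point. We never need to know that $Z(\varphi)$ is linear.

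Several ingredients come from earlier work. Reading generation from the degree zero part of the Fourier--Mukai transform is the point of view of Pareschi \cite{Par23}, who obtains generation by line bundles under a reducedness hypothesis. Hacon, Patakfalvi and Zhang \cite{HPZ19} treat the case where the relevant support is a single point, and trivialize unipotent bundles by isogenies; see also \cite{Zha20, Bau25b}. The comparison of $m$ with $m - 1$ in Section \ref{pluri} goes back to Popa and Schnell \cite{PS14}, and was brought to positive characteristic by Ejiri \cite{Eji24}. A contraction argument for finite sets of numerically trivial line bundles appears in \cite{FZ26}, following work of Ejiri. Diophantine results entered generic vanishing theory through \cite{PR04}.

\subsection{Notations}

\begin{itemize}
\item We work over an algebraically closed field $k$ of characteristic $p > 0$. Varieties are integral, and points are closed unless stated otherwise.
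\item The absolute Frobenius is denoted by $F$. Given $s > 0$, we write $q = p^s$.
\item Throughout, $A$ is an abelian variety of dimension $g$ with dual $\hA$. The line bundle corresponding to $\alpha \in \hA$ is $\cP_\alpha$.
\item Given $a \colon X \to A$, we denote by $a_n \colon X^{[n]} \to A$ its base change along $[n]$. The projection $X^{[n]} \to X$ is finite and flat.
\item A coherent sheaf $\cM$ is \emph{ample} if $\cO(1)$ is ample on $\bP(\cM) = \operatorname{Proj}\operatorname{Sym}\cM$.
\end{itemize}

\section{Preliminaries}

\subsection{Cartier modules}

A \emph{Cartier module} is a coherent sheaf $\cM$ together with a morphism $\theta \colon F^s_*\cM \to \cM$. It is \emph{nilpotent} if an iterate $\theta^e \colon F^{es}_*\cM \to \cM$ vanishes. A morphism with nilpotent kernel and cokernel is a \emph{nil--isomorphism}. The basic example is $\omega_X$ with the Cartier operator, for $X$ normal. This operator is surjective on the smooth locus.

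We use the following facts from \cite{BB11}.
\begin{itemize}
\item The images of the maps $\theta^e$ stabilize to an $F$--pure submodule $\sigma(\cM)$.
\item For $e \gg 0$, the kernel of the adjoint map $\cM \to F^{es,!}\cM$ is the largest nilpotent submodule of $\cM$.
\item Descending chains of $F$--pure submodules stabilize.
\end{itemize}

\subsection{The Fourier--Mukai transform and homogeneous bundles}\label{FMsection}

We denote by $\FM$ the symmetric Fourier--Mukai transform, on $A$ as well as on $\hA$, and we set
\[ T(\cM) \coloneqq \cH^0\FM(\cM). \]
The following properties are collected in \cite[Section 2.2]{Bau25a}; see also \cite{Muk81}.

\begin{enumerate}
\item[(F1)] The two transforms are mutually inverse contravariant equivalences of bounded derived categories. They send sheaves to complexes in degrees $[-g, 0]$, and skyscrapers $k(x)$ to line bundles.
\item[(F2)] For a homomorphism $f$, we have $\FM \circ Rf_* \cong L\widehat{f}^* \circ \FM$, and hence $\FM \circ Lf^* \cong R\widehat{f}_* \circ \FM$. Similarly $\FM \circ F_* \cong V^* \circ \FM$, where the Verschiebung $V$ is finite and flat and acts on points as multiplication by $p$.
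\item[(F3)] We have $H^i(A, \cM \otimes \cP_{-\alpha})^\vee \cong \Tor_i(\FM(\cM), k(\alpha))$. In particular, $\alpha \in \Supp T(\cM)$ if and only if $\Hom(\cP_\alpha, \cM) \neq 0$.
\item[(F4)] The sheaves of finite length supported at $\alpha$ are exactly the transforms of the bundles $\cU \otimes \cP_\alpha$ with $\cU$ unipotent.
\end{enumerate}

A \emph{homogeneous bundle} is a finite direct sum $\cV = \bigoplus_i \cU_i \otimes \cP_{\alpha_i}$ with the $\cU_i$ unipotent and non--zero. We call the $\alpha_i$ its \emph{weights}. By (F1) and (F4), there is an isomorphism
\begin{equation}\label{hom}
\Hom(\cV, \cM) \cong \Hom(T(\cM), T(\cV)),
\end{equation}
functorial in the coherent sheaf $\cM$.

\begin{lem}\label{weights}
Let $\cV$ and $\cV'$ be homogeneous bundles.
\begin{enumerate}
\item The bundle $\cV \otimes \cV'$ is homogeneous. Each of its weights is the sum of a weight of $\cV$ and a weight of $\cV'$.
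\item The bundle $F^s_*\cV$ is homogeneous. If $\beta$ is one of its weights, then $q\beta$ is a weight of $\cV$.
\item If all weights of $\cV$ are torsion, then $[n]^*\cV$ is trivial for $n$ sufficiently divisible.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is clear, and the second follows from (F2) and (F4). For the third, note that any infinitesimal neighborhood of $0 \in \hA$ lies in the kernel of a power of Frobenius, hence in the kernel of a power of $[p]$. A finite subscheme of $\hA$ supported at torsion points is therefore killed by some $[n]$. For such $n$, the sheaf $\FM([n]^*\cV) \cong [n]_*T(\cV)$ is a direct sum of copies of $k(0)$.
\end{proof}

We now state the two results of generic vanishing theory that we need. For an ample line bundle $\Lambda$ on $\hA$, let $\widehat{\Lambda}$ be its usual Fourier--Mukai transform. It is a vector bundle on $A$, and the pullback of $\widehat{\Lambda}^\vee$ by the isogeny $\phi_\Lambda \colon \hA \to A$ is a direct sum of copies of $\Lambda$.

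\begin{thm}[{\cite[Theorem 3.1.1]{HP16}, \cite[Section 3.1]{Bau25a}}]\label{HP}
Let $\{\cM_e\}_{e \geq 0}$ be an inverse system of coherent sheaves on $A$. Assume that for every ample $\Lambda$ on $\hA$, we have $H^i(A, \cM_e \otimes \widehat{\Lambda}^\vee) = 0$ for $i > 0$ and $e \gg 0$. Then for every $e$ there exists $e' \geq e$ such that $\cH^j\FM(\cM_e) \to \cH^j\FM(\cM_{e'})$ is zero for all $j \neq 0$.
\end{thm}

A \emph{$V$--module} is a coherent sheaf $\cN$ on $\hA$ with a morphism $\cN \to V^{s,*}\cN$. We write $\cN_{\mathrm{inj}}$ for the image of $\cN$ in $\varinjlim V^{es,*}\cN$. Its structural morphism is injective, and $\cN \to \cN_{\mathrm{inj}}$ is a nil--isomorphism.

\begin{thm}[{\cite[Theorem 3.2.1]{Bau25a} and its proof}]\label{equiv}
The functors $T$ exchange Cartier modules on $A$ and $V$--modules on $\hA$, and induce inverse anti--equivalences modulo nilpotent objects. For a Cartier module $\cM$, the natural map $T(T(\cM)) \to \cM$ is a nil--isomorphism.
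\end{thm}

\subsection{Small points}

The \emph{division group} of a finite set $S \subseteq \hA(k)$ is the group $\Gamma$ of points having a positive multiple in the subgroup generated by $S$. Whenever such a group appears, we fix a norm $\|\cdot\|$ on the finite--dimensional space $\Gamma \otimes \mathbb{R}$.

\begin{lem}\label{small}
Let $\Gamma$ be the division group of a finite set $S$, and let $Z \subseteq \hA$ be closed. If $Z$ contains points $\gamma \in \Gamma$ with $\|\gamma\|$ arbitrarily small, then $Z$ contains a torsion point.
\end{lem}

\begin{proof}
Choose a subfield $K \subseteq k$, finitely generated over $\Fpbar$, over which $\hA$, $Z$ and the points of $S$ are defined. Then $\Gamma \subseteq \hA(\overline{K})$. If $K = \Fpbar$, all these points are torsion.

Otherwise, let $\widehat{h}$ be the canonical height attached to a symmetric ample line bundle and a polarization of $K/\Fpbar$. It is a quadratic form on $\Gamma \otimes \mathbb{R}$, so $Z$ contains points of arbitrarily small height. The closures of the sets $\{z \in Z(\overline{K}) \mid \widehat{h}(z) < \varepsilon\}$ are non--empty, and stabilize as $\varepsilon \to 0$. Let $Z_0$ be an irreducible component of the stable value. For every $\varepsilon > 0$, the points of height less than $\varepsilon$ are dense in $Z_0$.

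By \cite[Theorem 1.1]{XY22}, a subvariety with this property has the form
\[ Z_0 = \tau + B + \operatorname{tr}(W_{\overline{K}}). \]
Here $\tau$ is a torsion point, $B$ is an abelian subvariety, $W$ is a subvariety of the $\overline{K}/\Fpbar$--trace of $\hA$, and $\operatorname{tr}$ is the trace homomorphism. Any $w \in W(\Fpbar)$ is torsion, so $\tau + \operatorname{tr}(w)$ is a torsion point of $Z$.
\end{proof}

\section{Global generation}

\subsection{The main technical statements}

\begin{defn}
Let $\cM$ be a coherent sheaf on $A$, and let $\varphi \colon \cM \to k(x)$ be a non--zero map to a skyscraper. We define $Z(\varphi)$ as the set of $\alpha \in \hA$ for which there exist a unipotent bundle $\cU$ and a morphism $h \colon \cU \otimes \cP_\alpha \to \cM$ with $\varphi \circ h \neq 0$.
\end{defn}

Any proper subsheaf of $\cM$ is killed by some $\varphi$. Hence, given $\Sigma \subseteq \hA(k)$, the sheaf $\cM$ is a quotient of a homogeneous bundle with weights in $\Sigma$ if and only if every $Z(\varphi)$ meets $\Sigma$.

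\begin{lem}\label{closed}
The set $Z(\varphi)$ is the support of the image of $T(\varphi) \colon T(k(x)) \to T(\cM)$. In particular, it is closed.
\end{lem}

\begin{proof}
Let $\mathcal{I}$ be this image. By \eqref{hom} and (F4), we have $\alpha \in Z(\varphi)$ if and only if some map from $T(\cM)$ to a sheaf of finite length supported at $\alpha$ is non--zero on $\mathcal{I}$. By Krull's intersection theorem, this happens exactly when $\mathcal{I}_\alpha \neq 0$.
\end{proof}

\begin{prop}\label{homogeneous}
Let $\{\cM_e = F^{es}_*\cG_e\}_{e \geq 0}$ be an inverse system of coherent sheaves on $A$ with surjective transition maps. Assume that for every isogeny $\phi \colon A' \to A$ and every ample line bundle $\Lambda$ on $A'$, there exists $e_0$ such that
\begin{equation}\label{van}
H^i(A', \phi^*\cG_e \otimes \Lambda^{q^e} \otimes P) = 0
\end{equation}
for all $i > 0$, $e \geq e_0$ and $P \in \Pic^0(A')$. Then $\cM_0$ is a quotient of a homogeneous bundle.
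\end{prop}

\begin{proof}
We first check the hypothesis of Theorem \ref{HP}, as in \cite[Section 3.1]{Bau25a}. Let $\Lambda$ be ample on $\hA$, and set $\cE_e = \cG_e \otimes F^{es,*}\widehat{\Lambda}^\vee$. Then $\phi_\Lambda^*\cE_e$ is a direct sum of copies of $\phi_\Lambda^*\cG_e \otimes \Lambda^{q^e}$. By \eqref{van} and (F3), its transform is a vector bundle in degree zero for $e \gg 0$. By (F2), this transform is the pushforward of $\FM(\cE_e)$ by an isogeny. Thus $\FM(\cE_e)$ is a maximal Cohen--Macaulay sheaf on a smooth variety, so it is locally free. Using (F3) again,
\[ H^i(A, \cM_e \otimes \widehat{\Lambda}^\vee) = H^i(A, \cE_e) = 0 \quad \text{for } i > 0. \]

The complexes $\tau_{<0}\FM(\cM_e)$ live in degrees $[-g, -1]$. A composition of $g$ morphisms between such complexes, each of them zero on cohomology sheaves, vanishes in the derived category. Applying Theorem \ref{HP} $g$ times, we find $e$ such that
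\[ \tau_{<0}\FM(\cM_0) \longrightarrow \FM(\cM_e) \]
is zero.

Let $\varphi \colon \cM_0 \to k(x)$ be non--zero, and suppose that $T(\varphi) = 0$. Since $\FM(k(x))$ is a sheaf, the morphism $\FM(\varphi)$ then factors through $\tau_{<0}\FM(\cM_0)$. Its composition with $\FM(\cM_0) \to \FM(\cM_e)$ is therefore zero. By (F1), the composition $\cM_e \to \cM_0 \to k(x)$ is zero, which contradicts surjectivity. Hence $Z(\varphi) \neq \emptyset$ by Lemma \ref{closed}.
\end{proof}

To pass to torsion weights, we measure how small the weights can be made.

\begin{defn}
Fix a division group $\Gamma$. The \emph{radius} $\rho(\cM) \in [0, \infty]$ of a coherent sheaf $\cM$ is the infimum of the numbers $c \geq 0$ such that $\cM$ is a quotient of a homogeneous bundle whose weights lie in $\Gamma$ and have norm at most $c$.
\end{defn}

The radius does not increase when passing to a quotient. By Lemma \ref{weights},
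\begin{equation}\label{radius}
\rho(\cM \otimes \cM') \leq \rho(\cM) + \rho(\cM') \qquad \text{and} \qquad \rho(F^s_*\cM) \leq \rho(\cM)/q.
\end{equation}

\begin{prop}\label{zero}
If $\rho(\cM) = 0$, then $\cM$ is a quotient of a homogeneous bundle with torsion weights. In particular, $[n]^*\cM$ is globally generated for $n$ sufficiently divisible.
\end{prop}

\begin{proof}
Each $Z(\varphi)$ is closed and contains points of $\Gamma$ of arbitrarily small norm. By Lemma \ref{small}, it contains a torsion point. The last assertion follows from Lemma \ref{weights}(3).
\end{proof}

\subsection{Cartier modules}

\begin{proof}[Proof of Theorem \ref{A}]
The system $\{F^{es}_*\cM\}$ has surjective transition maps, and satisfies \eqref{van} by Fujita vanishing \cite{Fuj83}. By Proposition \ref{homogeneous}, $\cM$ is a quotient of a homogeneous bundle. Let $\Gamma$ be the division group of its weights, so that $\rho(\cM) < \infty$. Since $\cM$ is a quotient of $F^s_*\cM$, we have $\rho(\cM) \leq \rho(\cM)/q$. Hence $\rho(\cM) = 0$, and Proposition \ref{zero} applies.
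\end{proof}

Here is a first consequence, which complements \cite[Theorem C]{Bau25a}.

\begin{cor}
Let $a \colon X \to A$ be a morphism from a normal proper variety, and let $U$ be the set of smooth points of $X$ which are isolated in their fiber. For $n$ sufficiently divisible, the pullback of $\omega_X$ to $X^{[n]}$ is generated by global sections over $U$, and $|n^{2g}K_X|$ has no base point in $U$.
\end{cor}

\begin{proof}
Let $X \xrightarrow{h} X_1 \xrightarrow{b} A$ be the Stein factorization. Then $h$ is an isomorphism over $h(U)$, and $\sigma(h_*\omega_X)$ agrees with $\omega_X$ there. As $b$ is finite, $\cM = b_*\sigma(h_*\omega_X)$ is $F$--pure and $a^*\cM \to \omega_X$ is surjective on $U$. Theorem \ref{A} gives the first assertion. For the second, choose a section which vanishes at no point above a given $x \in U$, and take its norm over the smooth locus of $X$.
\end{proof}

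We turn to ampleness. Let $B \subseteq A$ be an abelian subvariety, with quotient $\pi \colon A \to A/B$. Call a coherent sheaf $\cM$ \emph{$B$--invariant} if $[n]^*\cM \cong \pi^*\cG$ for some $n > 0$ and some coherent $\cG$. The same then holds for all multiples of $n$. Since $\pi^*$ is exact and fully faithful, the image of a morphism between $B$--invariant sheaves is $B$--invariant. The functor $F^! \cong F^*$ also preserves $B$--invariance.

\begin{prop}\label{invariant}
Let $\cM$ be an $F$--pure Cartier module on $A$. Let $\nu \colon C \to A$ be a non--constant morphism from a smooth projective curve, and let $B$ be the abelian subvariety generated by $\nu(C) - \nu(C)$. If $\nu^*\cM$ surjects onto a line bundle $Q$ of degree zero, then $\cM$ has a non--zero $B$--invariant Cartier quotient.
\end{prop}

\begin{proof}
Consider the exact sequence $0 \to \widehat{A/B} \to \hA \to \widehat{B} \to 0$. In this proof, call a closed subset of $\hA$ \emph{vertical} if its image in $\widehat{B}$ is a finite set of torsion points. Set $\cN = T(\cM)$.

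\emph{Step 1: $\cN_{\mathrm{inj}}$ has a non--zero subsheaf with vertical support.} Let $u \colon \cM \to \nu_*Q$ be the given non--zero map. For every $e$, the map $u \circ \theta^e$ is non--zero. By the proof of Theorem \ref{A} and Lemma \ref{weights}(2), its source $F^{es}_*\cM$ is a quotient of a homogeneous bundle with torsion weights. By \eqref{hom}, the composition
\[ T(\nu_*Q) \xrightarrow{T(u)} \cN \longrightarrow V^{es,*}\cN \]
is therefore non--zero for all $e$, and $\Supp T(\nu_*Q)$ contains a torsion point. By (F3), this support is $\{\alpha \mid \nu^*\cP_\alpha \cong Q\}$. The map $\nu^* \colon \hA \to \Pic^0(C)$ factors through a homomorphism $\widehat{B} \to \Pic^0(C)$ with finite kernel, so the support is vertical. The image of $T(\nu_*Q)$ in $\cN_{\mathrm{inj}}$ is the required subsheaf.

\emph{Step 2: a sub--$V$--module.} Let $\cN' \neq 0$ be the largest subsheaf of $\cN_{\mathrm{inj}}$ with vertical support. No associated point of $\cN_{\mathrm{inj}}/\cN'$ has vertical closure. The same is true of $V^{s,*}(\cN_{\mathrm{inj}}/\cN')$, since $V$ is flat and maps vertical subsets to vertical subsets. Hence the structural morphism sends $\cN'$ into $V^{s,*}\cN'$. It is injective, so $\cN'$ is not nilpotent. By Theorem \ref{equiv}, neither is the Cartier module $\cM' = T(\cN')$.

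\emph{Step 3: $\cM'$ is $B$--invariant.} The scheme--theoretic support of $\cN'$ maps into a finite subscheme of $\widehat{B}$ supported at torsion points. This subscheme is killed by some $[n]$, so $[n]_*\cN' \cong \widehat{\pi}_*\cN''$ for a sheaf $\cN''$ on $\widehat{A/B}$. By (F2) and the flatness of $[n]$ and $\pi$, we obtain $[n]^*\cM' \cong \pi^*T(\cN'')$.

\emph{Step 4: conclusion.} Let $\cM''$ be the quotient of $\cM'$ by its largest nilpotent submodule. It is non--zero. It is also $B$--invariant, being the image of $\cM' \to F^{es,!}\cM'$ for $e \gg 0$. The inclusion $\cN' \subseteq \cN_{\mathrm{inj}}$ gives a surjection $T(\cN_{\mathrm{inj}}) \to \cM''$ by (F1). By Theorem \ref{equiv}, we also have a nil--isomorphism $T(\cN_{\mathrm{inj}}) \to \cM$. It is surjective because $\cM$ is $F$--pure. Its kernel is nilpotent, and hence maps to zero in $\cM''$. Thus $\cM''$ is a quotient of $\cM$.
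\end{proof}

\begin{cor}\label{ample}
An $F$--pure Cartier module on $A$ is ample if and only if it has no non--zero Cartier quotient which is $B$--invariant for some $B \neq 0$.
\end{cor}

\begin{proof}
Quotients of ample sheaves are ample, and a non--zero $B$--invariant sheaf is not ample if $B \neq 0$. Conversely, $\cO_{\bP(\cM)}(1)$ is globally generated on a finite cover by Theorem \ref{A}. If it is not ample, it has degree zero on some curve. This curve is not contracted in $A$, so Proposition \ref{invariant} applies to its normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $B$ be a maximal abelian subvariety for which $\cM$ is $B$--invariant. By Theorem \ref{A}, we can write $[n]^*\cM \cong \pi^*\cG$ with $\pi^*\cG$ globally generated. Then $\cG$ is globally generated as well.

Suppose that $\cG$ is not ample. Then there is a non--constant morphism from a smooth projective curve $C_0$ to $A/B$ along which $\cG$ has an invertible quotient of degree zero. Let $C$ be a smooth complete intersection curve of very ample divisors on the smooth projective variety $W = C_0 \times_{A/B} A$. A morphism from $W$ to a projective variety which contracts $C$ is constant. Hence differences of points of $C$ and of $W$ generate the same abelian subvariety $B' \subseteq A$, and $B' \supsetneq B$. Apply Proposition \ref{invariant} to the composition $C \to A \xrightarrow{[n]} A$. Since $\cM$ is simple, it is $B'$--invariant, contradicting the choice of $B$.
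\end{proof}

\subsection{Pluricanonical sheaves}\label{pluri}

We keep the notation of Theorem \ref{C}, and set $L = K_X + \Delta$. By $F$--purity, there is $s > 0$ with $r \mid q - 1$ such that the trace map
\[ F^s_*\cO_X((1 - q)L) \longrightarrow \cO_X \]
is surjective. Let $\mathcal{K}$ be its kernel. In this subsection, $m$ and $m'$ denote multiples of $r$, and we write $\mathcal{R}_m = a_*\cO_X(mL)$.

Since $L$ is $a$--ample, there is $m_0 \geq 2$ such that for all $m, m' \geq m_0$:
\begin{itemize}
\item the higher direct images of $\cO_X(mL)$ and of $\mathcal{K}(mL)$ under $a$ vanish;
\item the maps $a^*\mathcal{R}_m \to \cO_X(mL)$ and $\mathcal{R}_m \otimes \mathcal{R}_{m'} \to \mathcal{R}_{m + m'}$ are surjective.
\end{itemize}
For $m \geq m_0$, set $m(e) = q^e(m - 1) + 1$, which is again a multiple of $r$. Twisting the trace map by $m(e)L$ and pushing forward gives a surjection $F^s_*\mathcal{R}_{m(e+1)} \to \mathcal{R}_{m(e)}$. We thus have a system of surjections
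\begin{equation}\label{system}
\cdots \longrightarrow F^{es}_*\mathcal{R}_{m(e)} \longrightarrow \cdots \longrightarrow F^s_*\mathcal{R}_{m(1)} \longrightarrow \mathcal{R}_m.
\end{equation}
If $p \nmid n$, all of this holds on the \'etale cover $X^{[n]}$ too, with the same $m_0$.

Fix a very ample divisor $\Theta$ on $A$. We will use repeatedly that a nef and $a$--ample divisor becomes ample after adding the pullback of an ample divisor.

\begin{lem}\label{regularity}
Let $m \geq m_0$, and let $N$ be a divisor on $A$ such that $(m - 1)L + a^*N$ is ample. Then $\mathcal{R}_m(N + g\Theta)$ is globally generated.
\end{lem}

\begin{proof}
For $1 \leq i \leq g$, set $N_i = N + (g - i)\Theta$. The group $H^i(A, (F^{es}_*\mathcal{R}_{m(e)})(N_i))$ is the $i$--th cohomology group on $X$ of the divisor
\[ mL + a^*N_i + (q^e - 1)\big((m - 1)L + a^*N_i\big). \]
It vanishes for $e \gg 0$ by Serre vanishing. By Castelnuovo--Mumford regularity, the sheaf $(F^{es}_*\mathcal{R}_{m(e)})(N + g\Theta)$ is then globally generated. We conclude by \eqref{system}.
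\end{proof}

\begin{lem}\label{nef}
The divisor $L$ is nef.
\end{lem}

\begin{proof}
Let $t \geq 0$ be minimal such that $L + ta^*\Theta$ is nef. Lemma \ref{regularity} applies to $N = (\lfloor (m - 1)t \rfloor + 1)\Theta$, so $mL + a^*(N + g\Theta)$ is nef. Hence $mt \leq (m - 1)t + g + 1$, that is, $t \leq g + 1$.

Now let $p \nmid n$. Since $[n]^*\Theta \equiv n^2\Theta$, the corresponding threshold for $a_n \colon X^{[n]} \to A$ is $n^2t$. The same argument gives $n^2t \leq g + 1$, so $t = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $m \geq m_0$. We first check that \eqref{system} satisfies \eqref{van}. Given $\phi \colon A' \to A$, let $a' \colon X' \to A'$ be the base change of $a$, and let $L'$ be the pullback of $L$. By flat base change, the group in \eqref{van} is the $i$--th cohomology group on the projective scheme $X'$ of
\[ mL' + a'^*\Lambda + a'^*P + (q^e - 1)\big((m - 1)L' + a'^*\Lambda\big), \]
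in additive notation. By Lemma \ref{nef}, the class $(m - 1)L' + a'^*\Lambda$ is ample. Fujita vanishing gives \eqref{van}, uniformly in $P$. By Proposition \ref{homogeneous}, the sheaf $\mathcal{R}_m$ is a quotient of a homogeneous bundle.

Choose such a bundle for each $m$ with $m_0 \leq m \leq 2m_0 + r$, and let $\Gamma$ be the division group of all their weights. Write $\rho_m = \rho(\mathcal{R}_m)$. By \eqref{radius} and the surjectivity of multiplication,
\[ \rho_{m + m'} \leq \rho_m + \rho_{m'} \quad \text{for all } m, m' \geq m_0. \]
Hence every $\rho_m$ with $m \geq m_0$ is finite, and $\rho_m/m$ converges to $\lambda \coloneqq \inf_{m \geq m_0} \rho_m/m$. On the other hand, \eqref{radius} and \eqref{system} give $\rho_m \leq \rho_{m(e)}/q^e$. Letting $e$ tend to infinity, we obtain
\[ m\lambda \leq \rho_m \leq (m - 1)\lambda. \]
Thus $\lambda = 0$, and $\rho_m = 0$ for all $m \geq m_0$.

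By Proposition \ref{zero}, there is $n$ such that $[n]^*\mathcal{R}_m$ is globally generated for $m_0 \leq m \leq 2m_0 + r$. By multiplication, the same $n$ works for all $m \geq m_0$. In particular, the pullback of $mL$ to $X^{[n]}$ is globally generated. Taking norms shows that $L$ is semiample.
\end{proof}

\subsection{Examples}\label{examples}

\begin{example}
Inseparable isogenies are needed in Theorem \ref{A}. The Cartier module $F_*\omega_A \cong F_*\cO_A$ is $F$--pure. Its pullback by an \'etale isogeny $A' \to A$ is $F_*\cO_{A'}$, which has rank $p^g$ and a one--dimensional space of sections.
\end{example}

\begin{example}
Theorem \ref{B} does not extend to a direct sum decomposition of $F$--pure modules. Let $A$ be an abelian surface containing an elliptic curve $E$, and let $D \subseteq A$ be a smooth ample curve. With the logarithmic Cartier operator,
\[ \cM = \omega_A(D) + \omega_A(E) \subseteq \omega_A(D + E) \]
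is $F$--pure. It is torsion--free of rank one, so it stays indecomposable after any isogeny. It is not ample, since it surjects onto $\omega_E \cong \cO_E$. It is not $B$--invariant for any $B \neq 0$, since its double dual is ample.
\end{example}

\begin{example}
Theorem \ref{C} fails for $m = 1$. For $p \geq 5$, Moret-Bailly \cite{MB81} constructed a generically smooth family of stable curves of genus two over $\bP^1$ with Hodge bundle $\cO(-1) \oplus \cO(p)$. Let $a \colon X \to E$ be its pullback to an elliptic curve covering $\bP^1$. The surface $X$ has singularities of type $A$, so it is $F$--pure, and $K_X$ is $a$--ample. But $a_*\omega_X$ has a direct summand of negative degree.
\end{example}

\begin{example}
\'Etale covers do not suffice in Theorem \ref{D}. Let $E$ be a supersingular elliptic curve. The subgroups $\alpha_p \subseteq E^2$ are parametrized by $\bP^1$, and the quotients form a non--isotrivial abelian scheme over $\bP^1$ \cite{MB81}. Let $X \to Y$ be its pullback to a curve of genus at least two covering $\bP^1$. Then $X$ is smooth and finite over $(E^2)^{(p)} \times Y$, hence over an abelian variety, and $X \to Y$ is its Iitaka fibration. If an \'etale cover of $X$ were the product of an abelian surface and a curve, the fibers of $X \to Y$ would be \'etale quotients of bounded degree of a fixed abelian surface. They would then fall into finitely many isomorphism classes.
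\end{example}

\section{The structure of varieties of maximal Albanese dimension}

We start with a standard observation.

\begin{lem}\label{field}
Let $a \colon X \to A$ be a surjective, separable and generically finite morphism from a normal projective variety. If $a$ does not factor through a non--trivial \'etale isogeny, then the generic fiber of $a_n \colon X^{[n]} \to A$ is the spectrum of a field for every $n$.
\end{lem}

\begin{proof}
Write $[n]$ as a purely inseparable isogeny followed by an \'etale one. The base change of $X$ by the \'etale isogeny is normal, and it is connected by hypothesis. Its function field is a finite separable extension of that of the base, so it remains a field after a purely inseparable base change.
\end{proof}

As a first application, we obtain an analogue of a theorem of Debarre \cite{Deb06}.

\begin{cor}
Let $A$ be simple, and let $a \colon X \to A$ be a finite surjective morphism of degree prime to $p$ from a smooth variety. If $a$ does not factor through a non--trivial isogeny, then $\cE = (a_*\cO_X/\cO_A)^\vee$ is ample.
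\end{cor}

\begin{proof}
Pullback and trace of forms give a splitting $a_*\omega_X \cong \omega_A \oplus \cE$ of Cartier modules, so $\cE$ is $F$--pure. If it is not ample, then $[n]^*\cE$ has a non--zero trivial quotient for some $n$, by Corollary \ref{ample}. Dualizing gives $h^0(X^{[n]}, \cO) \geq 2$. But $X^{[n]}$ is flat over $A$, hence integral by Lemma \ref{field}.
\end{proof}

The next statement is the main theorem of \cite{HPZ19} when $X$ is smooth. We need it for normal varieties, so we include a proof. Its last paragraph is the argument of \cite{HPZ19}.

\begin{prop}\label{kappazero}
Let $X$ be a normal projective variety of maximal Albanese dimension with $\kappa(X) \leq 0$. Then its Albanese morphism $a \colon X \to A$ is birational.
\end{prop}

\begin{proof}
By \cite[Proposition 1.4]{HPZ19}, which is stated for normal varieties, $a$ is separable onto its image. Hence $k(X) = k(a(X)) \cdot k(X)^{p^e}$ for every $e$. If a rational top form $\eta$ is such that the $e$--th iterate of the Cartier operator kills $k(a(X)) \cdot \eta$, it therefore kills $k(X) \cdot \eta$, and so $\eta = 0$. Thus $a_*\omega_X$ has no non--zero nilpotent submodule, and a minimal non--zero $F$--pure submodule $\cM \subseteq a_*\omega_X$ is simple. Write $[n]^*\cM \cong \pi^*\cG$ as in Theorem \ref{B}.

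Let $X'$ be the normalization of a reduced irreducible component of $X^{[n]}$, with its maps $\mu \colon X' \to X$ and $a' \colon X' \to A$. Since $\mu$ is finite and surjective, $\kappa(\mu^*K_X) \leq 0$. We have a generically surjective map $a'^*\pi^*\cG \to \cO_{X'}(\mu^*K_X)$. If $H$ is ample on $A/B$, then $(\operatorname{Sym}^l\cG)(-H)$ is globally generated for $l \gg 0$. Hence $l\mu^*K_X - a'^*\pi^*H$ is linearly equivalent to an effective divisor, which forces $\pi \circ a'$ to be constant. As $a(X)$ generates $A$, we get $B = A$. Then $[n]^*\cM$ is a non--zero trivial bundle, so $a$ is surjective.

The Cartier module $\sigma(a_*\omega_X)$ is now torsion--free of rank $\deg a$. After enlarging $n$, its pullback by $[n]$ is globally generated. By Lemma \ref{field}, the global sections of this pullback inject into $H^0(X', \mu^*K_X)$, which has dimension at most one. Hence $\deg a = 1$.
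\end{proof}

We also need a version over imperfect fields. Let $W$ be a normal projective variety over a field $K$ of characteristic $p$, with $K$ algebraically closed in $K(W)$. Denote by $\overline{W}$ the normalization of $(W_{\overline{K}})_{\mathrm{red}}$. By \cite[Theorem 4.2]{Tan18}, the pullback of $K_W$ to $\overline{W}$ is linearly equivalent to $K_{\overline{W}} + D$ with $D \geq 0$, and $D$ can be chosen non--zero if $W_{\overline{K}}$ is not normal.

\begin{lem}\label{imperfect}
Assume that $\kappa(W) \leq 0$, and that $W$ has a morphism to an abelian variety over $K$ which is generically finite onto its image. Let $W \to W_1$ be the first map of its Stein factorization. Then $W_1$ is a torsor under an abelian variety over $K$.
\end{lem}

\begin{proof}
Iitaka dimensions are unchanged by extensions of the ground field and by finite covers, so $\kappa(K_{\overline{W}} + D) \leq 0$. By Proposition \ref{kappazero}, the Albanese morphism of $\overline{W}$ is birational. Its target is finite over the given abelian variety, so it coincides with $\overline{W}_1$. Thus $\overline{W}_1$ is an abelian variety.

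Let $h \colon \overline{W} \to \overline{W}_1$ be the birational morphism. Since $\overline{W}_1$ is smooth, $K_{\overline{W}}$ is represented by an effective exceptional divisor containing every $h$--exceptional prime divisor. Hence $h^*h_*D \leq l(K_{\overline{W}} + D)$ for some $l$, and $\kappa(h_*D) \leq 0$. An effective divisor on an abelian variety with this property is zero. The pullback of $K_{W_1}$ to $\overline{W}_1$ is linearly equivalent to $h_*(K_{\overline{W}} + D)$, so it is trivial.

By Tanaka's theorem applied to $W_1$, the scheme $(W_1)_{\overline{K}}$ is normal, and hence an abelian variety. Such a variety is a torsor under $\operatorname{Aut}^0_{W_1/K}$, which is an abelian variety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
\emph{Step 1: the generic fiber of the Iitaka fibration.} In case (ii), $K_X$ is semiample by Theorem \ref{C}. Let $f \colon X \to Y$ be the associated fibration, with generic fiber $W$ over $K = k(Y)$. Then $K_W$ is torsion. Since $K_X$ is $a$--ample, every fiber of $f$ is finite over $A$.

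In case (i), we have $\kappa(X) \geq 0$ by \cite[Theorem C]{Bau25a}. Choose a pluricanonical map whose image has dimension $\kappa(X)$. Let $K$ be the algebraic closure in $k(X)$ of the function field of this image, and let $Y$ be the normalization of the image in $K$. Every ratio of two pluricanonical sections lies in $K$. Let $f \colon X' \to Y$ be the normalized graph, with generic fiber $W$, and let $H$ be the pullback to $Y$ of a hyperplane.

We claim that $\kappa(W) \leq 0$. Otherwise, for some $m$ and $l$, the divisor $mK_{X'} + lf^*H$ has two sections whose ratio is not in $K$. The pushforward of $f^*H$ to $X$ is the moving part of a pluricanonical system. The ratio is therefore also a ratio of pluricanonical sections on $X$, a contradiction.

In both cases, let $W \to W_1 \to A_K$ be the Stein factorization. By Lemma \ref{imperfect}, $W_1$ is a torsor under an abelian variety $G$ over $K$, of dimension $\dim X - \kappa(X)$.

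\emph{Step 2: the action.} By rigidity, $W_1 \to A_K$ is equivariant for a homomorphism $u \colon G \to A_K$ with finite kernel. By Chow's theorem, the abelian subvarieties of $A_K$ are defined over $k$, so $u(G) = B_K$ for some $B \subseteq A$. Choose an isogeny $v \colon B_K \to G$ with $u \circ v = [d]$. Through $v$, the group $B_K$ acts transitively on $W_1$. This gives a rational action of $B$ on $X_1$ such that
\begin{equation}\label{action}
a(b \cdot x) = a(x) + db,
\end{equation}
where $a$ now denotes the map $X_1 \to A$.

The action is regular. In case (i), this holds because $B \times X_1$ is normal and $X_1$ is finite over $A$. In case (ii), the map $(b, x) \mapsto (b, b \cdot x)$ is a birational self--map of the smooth variety $B \times X$, lying over an automorphism of $B \times A$. It therefore preserves the relative canonical algebra over $B \times A$. Since $B \times X$ is the relative $\operatorname{Proj}$ of this algebra, the map is an automorphism.

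The stabilizers are finite by \eqref{action}. Choose an abelian subvariety $B' \subseteq A$ complementary to $B$ up to isogeny. Let $A' = B \times B'$ map to $A$ by $(b, b') \mapsto db + b'$, and set $Z = X_1 \times_A B'$. By \eqref{action},
\[ X_1 \times_A A' \longrightarrow B \times Z, \qquad (x, b, b') \longmapsto \big(b, (-b) \cdot x\big) \]
is an isomorphism. This settles case (i). From now on, assume (ii).

\emph{Step 3: all fibers are orbits.} Let $\pi \colon A \to A/B$ be the quotient, and let $H$ be a general very ample divisor on $A/B$. The divisor $a^*\pi^*H$ does not dominate $Y$. Hence $lK_X \sim a^*\pi^*H + E$ for some $l > 0$ and some $E \geq 0$. Choose a power $q$ of $p$ larger than all multiplicities of $E$. Then the pair $(X, \frac{1}{q - 1}E)$ is $F$--pure, and its log canonical divisor is $a$--ample. It is nef by Lemma \ref{nef}, which means that
\begin{equation}\label{delta}
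K_X - \delta\, a^*\pi^*H \ \text{ is nef, where } \delta = \frac{1}{q - 1 + l}.
\end{equation}
Consequently, $\pi \circ a$ contracts every fiber of $f$. Being finite over $A$, such a fiber has dimension at most $\dim B$. It is also connected and stable under $B$, and all orbits are closed of dimension $\dim B$. So it is a single orbit.

\emph{Step 4: the pushforwards.} The sheaf $\mathcal{R}_m = a_*\omega_X^{\otimes m}$ is equivariant for the action $y \mapsto y + db$ of $B$ on $A$. Hence $[d]^*\mathcal{R}_m$ is equivariant for ordinary translations by $B$, and descends to $A/B$. By Theorem \ref{C}, for $m \geq m_0$ and $n$ sufficiently divisible we have $[n]^*\mathcal{R}_m \cong \pi^*\cG$ with $\cG$ globally generated.

Let $j$ be prime to $p$, and set $N = \Theta - \lfloor \delta j^2 \rfloor \pi^*H$. By \eqref{delta}, the divisor $(m - 1)K_{X^{[j]}} + a_j^*N$ is ample. By Lemma \ref{regularity}, the sheaf
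\[ ([j]^*\mathcal{R}_m)\big((g + 1)\Theta - \lfloor \delta j^2 \rfloor \pi^*H\big) \]
is globally generated. Letting $j$ tend to infinity, we see that $\cO(1) - \delta\pi^*H$ is nef on $\bP(\mathcal{R}_m)$. Hence $\cO(1) - \delta n^2H$ is nef on $\bP(\cG)$, and $\cG$ is ample.
\end{proof}

\end{document}
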